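\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cN{\mathcal{N}}
\newcommand\fA{\mathfrak{A}}
\newcommand\inpr[2]{\langle #1,#2\rangle}
\newcommand\rk[2]{|#1\rangle\langle #2|}
\newcommand\HS{\mathrm{HS}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dist{\operatorname{dist}}

\begin{document}
\title[Type III $E_0$-semigroups as deformations]{Type III $E_0$-semigroups as deformations of spatial ones, and their classification in small dimension}
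\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every $E_0$-semigroup a number in $[0,1]$, its dimension, which is $0$ in the type I case and at most $1/5$ for the first type III example of Powers.
We show that the $E_0$-semigroups of dimension less than $1/3$ are classified up to cocycle conjugacy by a spatial product system with a unit, together with a second cohomology class, and we determine the range of this invariant.
The semigroup is of type III exactly when the class is non-zero.
If the spatial system is of type I, the class is an explicit kernel modulo square integrable kernels.
We also show that every product system of dimension less than $1$ is a H\"older perturbation of a spatial one.
\end{abstract}

\maketitle

\section{Introduction}
The central problem about $E_0$-semigroups of $B(H)$ is to find computable complete invariants for cocycle conjugacy (see \cite{Ar4}).
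W. Arveson reduced it to the isomorphism problem for product systems, and solved it in the type I case, where the only invariant is the index \cite{Arv}.
A type II system still has a unit, and the random sets of B. Tsirelson \cite{T1} and V. Liebscher \cite{L} describe how its vectors deviate from that unit.
A type III system offers no such point of reference.

Accordingly, type III systems have been studied one family at a time.
After the first example of R. T. Powers \cite{Po} came the Gaussian examples of Tsirelson \cite{T1}, their generalizations \cite{BS}, \cite{IS1}, and recently the infinite products of random sets of R. Floricel \cite{Fl}.
M. Izumi and R. Srinivasan \cite{IS2} studied the Toeplitz CAR flows, the family to which Powers' example belongs.
They proved that such a flow is of type I if its symbol is a square integrable perturbation of a constant, and of type III otherwise.
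Using type I factorizations, they also found uncountably many cocycle conjugacy classes among these flows.
Each of these works starts from a particular construction; see \cite{I} for a survey.
As far as we know, no intrinsically defined class containing type III examples has been classified.

The purpose of this paper is to classify such a class.
Cut the unit interval into $n$ equal cells, and count the cells in which a vector of the product system $E$ is not in a fixed pure state.
Roughly speaking, the \textit{dimension} $d(E)$ is the least $\mu$ for which the expected count is $O(n^\mu)$ on a dense set of vectors (Definition \ref{def:dim}).
No unit and no field operator enters the definition.
We first show that if $d(E)<1$, then a small change of the multiplication makes $E$ spatial (Theorem \ref{deformation}).
Our main result, Theorem \ref{main}, concerns the case $d(E)<1/3$.
Here $E$ determines a spatial system $F$ with a unit $v$, and the change of multiplication determines a class $[c]$ in a second cohomology group of $(F,v)$.
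We show that
$$E\longmapsto (F,v,[c])$$
is a bijection between the isomorphism classes of product systems of dimension less than $1/3$ and those of such triples.
Thus, in this range, the classification of type III systems is reduced to that of spatial systems and their automorphisms, together with a linear problem.

When $F$ is of type I$_N$, the linear problem can be solved explicitly.
The invariant is then a sequence of translation invariant $n$-point kernels, $n\geq 2$, modulo square integrable ones and modulo $U(N)$ (Theorem \ref{fock}).
Powers' example is of this kind, with $N=2$ and a two-point kernel which is essentially the Fourier transform of its symbol (Theorem \ref{toeplitz}).
In this range the square integrability criterion of \cite{IS2} is therefore a special case of the fact that $E$ is spatial if and only if $[c]=0$.
We also find that the gauge group of a spatial system of dimension less than $1/3$ is transitive on normalized units, a property that fails in general \cite{T2}.
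We do not classify the type II systems themselves, and in dimension $1/3$ or more we prove only Theorem \ref{deformation}.
We do not know whether the bound $1/3$ is optimal.

The cohomology we use is a local version of the one introduced by O. Margetts and R. Srinivasan \cite{MS}, who applied its defective part to distinguish super-product systems.
We change the multiplication by conjugating with local unitaries, one length scale after another.
This idea comes from entanglement renormalization \cite{V}, \cite{HOVV}.
Units and isomorphisms are then obtained as limits over partitions, in the spirit of the sewing lemmas of \cite{G}, \cite{FPM}, \cite{Le} and of the construction of units in \cite{LS}.
The versions needed here are proved in full.

\section{Preliminaries}
All families of vectors, operators and scalars are understood to be Borel.
Unless stated otherwise, an estimate or an identity involving intervals is asserted for all sufficiently short intervals.
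The constants implicit in $\lesssim$ and $O(\cdot)$ do not depend on the intervals, and $O(\cdot)$ refers to the norm.

We write $\rk{\xi}{\zeta}$ for the operator $\inpr{\cdot}{\zeta}\xi$.
If $P,P'$ are the projections onto normalized vectors $u,u'\in H$, then
$$\|P-P'\|=\|(1-P')u\|=(1-|\inpr{u}{u'}|^2)^{1/2}.$$
Letting them act on the first factor of $H\otimes H'$, we get
\begin{equation}\label{rankone}
\|P-P'\|\,\|P\xi\|=\|(1-P')P\xi\|\leq \|(1-P)\xi\|+\|(1-P')\xi\|.
\end{equation}
For $b\perp u$ we set $R(b)=\exp(\rk{b}{u}-\rk{u}{b})$, the vector $u$ being clear from the context.
Then $\|R(b)-1\|\leq\|b\|$ and $R(b)u=u+b+O(\|b\|^2)$.
If $\inpr{u'}{u}\geq0$, then $u'=R(b)u$ for some $b\perp u$ with $\|b\|\leq\frac{\pi}{2}\|P-P'\|$.

\subsection{Product systems}
Our reference is \cite{Arv}.
A product system is a Borel field of separable Hilbert spaces $E(t)$, $t>0$, with an associative Borel multiplication that identifies $E(s)\otimes E(t)$ with $E(s+t)$.
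Isomorphism classes of product systems correspond bijectively to cocycle conjugacy classes of $E_0$-semigroups.
A unit is a non-zero section with $v_sv_t=v_{s+t}$, and $E$ is spatial if it has a unit.

For an interval $I$ we set $E(I)=E(|I|)$, and for $J\subset I$ we regard $B(E(J))$ as a subalgebra of $B(E(I))$.
We use two standard facts.
\begin{itemize}
\item[(A1)] A Borel function $\omega:(0,\infty)^2\to\T$ with $\omega(r,s)\omega(r+s,t)=\omega(r,s+t)\omega(s,t)$ has the form $f(s)f(t)/f(s+t)$ with $f$ Borel \cite[Section 3.4]{Arv}.
\item[(A2)] The subalgebras $B(E(t))\otimes1$ of $B(E(1))$ have trivial intersection. This follows from the continuity of an associated $E_0$-semigroup at $0$.
\end{itemize}

A point $y$ cuts $I=(x,z)$ into $I^-=(x,y)$ and $I^+=(y,z)$.
A family $H_t$ is also written $H(I)$ or $H_I$ with $t=|I|$, and a family $h_{s,t}$ is also written $h(I;y)$ with $s=|I^-|$ and $t=|I^+|$.
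\textit{The letter $r$ always denotes the length $|I|=s+t$.}
For $x<y<y'<z$ we set
\begin{align*}
\delta H(I;y)&=H(I)-H(I^-)-H(I^+),\\
\delta h(I;y,y')&=h(I;y')+h((x,y');y)-h(I;y)-h((y,z);y').
\end{align*}
Note that $\delta\delta H=0$.

Let $\pi_k(I)$ be the partition of $I=(x,z)$ by the points of $x+2^{-k}\Z$.
A refinement of a partition is called \textit{simple} if each cell is cut at most once.
Thus $\pi_{k+1}(I)$ is a simple refinement of $\pi_k(I)$.
Moreover,
\begin{equation}\label{grid}
\text{$\pi_k(I)$ and $\pi_k(I^-)\cup\pi_k(I^+)$ have a common simple refinement.}
\end{equation}

\subsection{Vacua and dimension}
\begin{definition}\label{def:dim}
A \textit{vacuum} of $E$ is a family $p$ of rank one projections $p_t\in B(E(t))$; only its values for small $t$ will matter. We set $q_J=1-p_J$.
The vacuum is \textit{$\eta$-H\"older} if
$$\|p_{s+t}-p_s\otimes p_t\|\lesssim r^\eta.$$
For $0<\eta<1/2$ and $\xi\in E(I)$, let
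$$[\xi]=\sup_{J\subset I}|J|^{-\eta}\|q_J\xi\|,$$
where $J$ runs over all subintervals.
We call $\xi$ \textit{$\eta$-regular} if $[\xi]<\infty$, and we call $p$ \textit{$\eta$-regular} if such vectors are dense in $E(1)$.
The \textit{dimension} $d(E)$ is the infimum of $1-2\eta$ over all $\eta$ for which $E$ has an $\eta$-regular vacuum, and $d(E)=1$ if there is no such $\eta$.
\end{definition}

A family of vectors is \textit{uniformly $\eta$-regular} if $\|\xi\|+[\xi]$ is bounded on it.
Two vacua with $\|p_t-p'_t\|\lesssim t^\eta$ give the same $\eta$-regular vectors and the same uniformly $\eta$-regular families.
For a normalized unit $v$ we write $p^v_t=\rk{v_t}{v_t}$.

\begin{lemma}\label{vacuum} Let $p$ be an $\eta$-regular vacuum of $E$.
\begin{itemize}
\item[(i)] $p$ is $\eta$-H\"older.
\item[(ii)] We have $[\xi\zeta]\lesssim(\|\xi\|+[\xi])(\|\zeta\|+[\zeta])$, and the $\eta$-regular vectors are dense in $E(t)$ for all $t>0$.
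\item[(iii)] There is a uniformly $\eta$-regular family of normalized vectors $u_t\in E(t)$ with $\|p_t-\rk{u_t}{u_t}\|\lesssim t^\eta$.
\item[(iv)] If $p'$ is another $\eta$-regular vacuum, or if $p'=p^v$ for a normalized unit $v$, then $\|p_t-p'_t\|\lesssim t^\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a normalized $\eta$-regular vector $\xi_0\in E(1)$.

(i) Apply \eqref{rankone} to $p_{s+t}$, $p_s\otimes p_t$ and $\xi_0$.

(ii) Only an interval $J$ containing the junction of $\xi\zeta$ needs comment. If the junction cuts it into $J^-$ and $J^+$, then
$$\|q_J(\xi\zeta)\|\leq\|p_J-p_{J^-}p_{J^+}\|\|\xi\|\|\zeta\|+\|q_{J^-}\xi\|\|\zeta\|+\|\xi\|\|q_{J^+}\zeta\|.$$
For $t<1$, partial inner products of regular vectors of $E(1)$ with vectors of $E(1-t)$ are regular, and they are total in $E(t)$. For $t>1$ take products.

(iii) Write $p_{(0,t)}\xi_0=e_t\zeta_t$, where $e_t$ is a normalized vector in the range of $p_t$. Then $\|\zeta_t\|\to1$ as $t\to0$.
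The partial inner product $u'_t\in E(t)$ of $\xi_0$ with $\zeta_t$ satisfies $p_tu'_t=\|\zeta_t\|^2e_t$ and $[u'_t]\leq[\xi_0]$. Put $u_t=u'_t/\|u'_t\|$.

(iv) In both cases $p'$ is $\eta$-H\"older, and $p'_{(0,t)}\to1$ strongly on $E(1)$ as $t\to0$.
For a regular vacuum the convergence follows by density. For a unit the projections increase, and we use (A2).
Hence $\Delta(t)=\|p_t-p'_t\|\to0$ by \eqref{rankone}.
Since $\|p_t\otimes p_t-p'_t\otimes p'_t\|=\Delta(t)(2-\Delta(t)^2)^{1/2}$ and $\eta<1/2$, there is $\kappa>2^\eta$ such that
$\kappa\Delta(t)\leq\Delta(2t)+O(t^\eta)$ for small $t$.
Iterating this inequality shows that $\Delta(t)/t^\eta$ is bounded.
\end{proof}

\subsection{Cohomology of a spatial system}
Let $F$ be a product system with a normalized unit $v$.
For $J\subset I$ we embed $F(J)$ into $F(I)$ by multiplying with $v$ on both sides, and we usually drop the index of $v$.
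The operations $\delta$ then make sense for families of vectors.
A \textit{cocycle} is a family $c_{s,t}\in F(s+t)\ominus\C v$, defined for small $s+t$, with $\delta c=0$.
It is a \textit{coboundary} if $c=\delta b$ for a bounded family $b_t\in F(t)\ominus\C v$, defined for small $t$.

\begin{definition}
Let $Z(F,v)$ be the space of cocycles that are uniformly $\eta$-regular with respect to $p^v$ for some $\eta>1/3$.
Let $H^2(F,v)$ be its quotient by the coboundaries it contains.
\end{definition}

Taking $J=I$ in the definition of $[c]$, we see that a uniformly $\eta$-regular cocycle satisfies $\|c\|\lesssim r^\eta$.
The next lemma shows that exponents above $1/2$ carry no information.

\begin{lemma}\label{sewing} Let $\beta>1/2$.
\begin{itemize}
\item[(i)] If a product system has a $\beta$-H\"older vacuum $p$, then it has a normalized unit $v$ with $\|p^v_t-p_t\|\lesssim t^\beta$.
\item[(ii)] A cocycle with $\|c\|\lesssim r^\beta$ is a coboundary.
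\end{itemize}
\end{lemma}

\begin{proof}
Let $\pi$ be a partition of $I$ into $n$ cells of length at most $\ell$, and let $\pi'$ be a simple refinement.

(i) Put $p_\pi=\prod_{J\in\pi}p_J$. The overlap of two product vectors is the product of the overlaps, so $\|p_\pi-p_{\pi'}\|^2\lesssim n\ell^{2\beta}$.
Hence, for every $I$, the sequence $p_{\pi_k(I)}$ converges in norm to a rank one projection $P_I$.
For short $I$, starting from the last $k$ for which $\pi_k(I)$ is trivial, we get $\|P_I-p_I\|\lesssim|I|^\beta$.
By \eqref{grid} we have $P_I=P_{I^-}P_{I^+}$, and (A1) provides a normalized unit in the range of $P$.

(ii) Cut $I$ at the points of $\pi$ one at a time, and let $c(\pi)$ be the sum of the corresponding values of $c$.
The order is immaterial because $\delta c=0$.
The difference $c(\pi')-c(\pi)$ is a sum of vectors in the mutually orthogonal spaces $F(J)\ominus\C v$, $J\in\pi$, so its squared norm is $O(n\ell^{2\beta})$.
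Thus $b(I)=\lim_kc(\pi_k(I))$ exists and is bounded, and \eqref{grid} gives $b(I)=c(I;y)+b(I^-)+b(I^+)$.
\end{proof}

\section{A deformation theorem}
The purpose of this section is to prove the following theorem, and to prepare the construction on which the classification rests.

\begin{theorem}\label{deformation} Let $E$ be a product system and $0<\eta\leq1/2$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $E$ has an $\eta$-H\"older vacuum.
\item[(ii)] There are a spatial product system $F$ and unitaries $V_t:E(t)\to F(t)$ with $\|V_{s+t}-V_s\otimes V_t\|\lesssim(s+t)^\eta$.
\end{itemize}
In particular, (ii) holds for some $\eta$ whenever $d(E)<1$.
\end{theorem}

For the next two lemmas we fix an $\eta$-H\"older vacuum $p$ and a family of skew-adjoint operators $h(I;y)\in B(E(I))$ such that
\begin{equation}\label{hyp}
\|h(I;y)\|\lesssim r^\eta,\qquad\|\delta h(I;y,y')\,p_I\|\lesssim r^{2\eta}
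\end{equation}
for $r\leq\ell_0$. We call $h$ \textit{regular} if moreover $\|q_Jh(I;y)\|\lesssim|J|^\eta$ for all $J\subset I$.

Let $\ell_j=2^{-j}\ell_0$, and let $w_j(m)$ be the interval of length $\ell_j$ with midpoint $m$, which we call a \textit{window}.
For an interval $I$ of any length we set
\begin{equation}\label{Hj}
H^j(I)=\frac1{\ell_j}\int_Ih(I\cap w_j(m);m)\,dm,\qquad D^j=\delta H^j,
\end{equation}
the integral being taken in the weak sense. Put
$$\varepsilon_j=\min(\ell_j,r)^{1+\eta}/\ell_j.$$
Then $\varepsilon_j\leq\ell_j^\eta$ and $\sum_{j\geq0}\varepsilon_j\lesssim r^\eta$.

\begin{lemma}\label{average} We have $\|D^j\|\lesssim\varepsilon_j$ for all intervals, and for $r\leq\ell_0$,
$$\Big\|\Big(\sum_{j\geq0}D^j(I;y)-h(I;y)\Big)p_I\Big\|\lesssim r^{2\eta}.$$
\end{lemma}

\begin{proof}
Only those $m\in I$ whose window $w=w_j(m)$ contains $y$ contribute to $D^j(I;y)$.
They form a set of measure at most $\min(\ell_j,r)$, which gives the first claim.

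For an interval $w$ containing $y$, put $g(w)=h(I\cap w;y)$.
Let $f_j$ be the mean of $g$ over all windows of length $\ell_j$ containing $y$.
Given such a window $w$ with midpoint $m$, let $w'$ be the half of $w$ that contains $y$.
If $m\in I$ and $y<m$, the contribution of $m$ to $D^j$ is
$$h(I\cap w;m)-h(I^+\cap w;m)=g(w)-g(w')+\delta h(I\cap w;y,m).$$
If $m\in I$ and $m<y$, it is $g(w)-g(w')-\delta h(I\cap w;m,y)$.
If $m\notin I$, there is no contribution, and $g(w)=g(w')$.
As $w$ runs through the windows of length $\ell_j$ containing $y$, its half $w'$ runs twice through those of length $\ell_{j+1}$.
Therefore $D^j=f_j-f_{j+1}+e_j$, where $e_j$ collects the terms with $\delta h$.

For $J=I\cap w$, the H\"older condition gives $\|q_Jp_I\|\lesssim r^\eta$. Hence such a term $\delta h\in B(E(J))$ satisfies
$$\|\delta h\,p_I\|\leq\|\delta h\,p_J\|+\|\delta h\|\|q_Jp_I\|\lesssim|J|^\eta r^\eta,$$
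and so $\|e_jp_I\|\lesssim\varepsilon_jr^\eta$.
Finally $f_j\to0$, and $f_0=h(I;y)+O(r^{1+\eta})$, because the windows of length $\ell_0$ containing $y$ but not $I$ form a set of measure $r$.
Summing over $j$ finishes the proof.
\end{proof}

\begin{lemma}\label{twist} There are unitaries $C_{s,t}\in B(E(s+t))$, defined for all $s,t>0$, such that $\xi\circ\zeta=C_{s,t}(\xi\zeta)$ makes $E$ a product system, and
\begin{equation}\label{C}
\|C-1\|\lesssim r^\eta,\qquad\|(C-1-h)p_I\|\lesssim r^{2\eta}.
\end{equation}
Let $p^\circ_J\in B(E(I))$ be the copy of $p_{|J|}$ formed with the new multiplication. If $h$ is regular, then
\begin{equation}\label{transfer}
\|p^\circ_J-p_J\|\lesssim|J|^{\eta'}\quad\text{for every }\eta'<\eta,
\end{equation}
uniformly over all intervals $I\supset J$.
\end{lemma}

\begin{proof}
Put $W_{-1}=1$, $W_n(I)=e^{-H^n(I)}W_{n-1}(I)$, and
$$C_n(I;y)=W_n(I)^*\big(W_n(I^-)\otimes W_n(I^+)\big).$$
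The multiplication $C_n(\xi\zeta)$ is the original one transported by $W_n$, so it is associative. We have
$$C_n=W_{n-1}(I)^*G_nW_{n-1}(I)\,C_{n-1},\qquad G_n=e^{H^n(I)}e^{-H^n(I)+D^n}.$$
Since $\|G_n-1\|\leq\|D^n\|\lesssim\varepsilon_n$, the sequence $C_n$ converges in norm.
Its limit $C$ defines an associative Borel multiplication, and $\|C-1\|\lesssim r^\eta$.

The operator $D^n$ is localized within distance $\ell_n$ of $y$.
For $i\leq n$ it therefore commutes with the integrand of $H^i(I)$ unless $|m-y|<2\ell_i$, whence $\|[H^i(I),D^n]\|\lesssim\varepsilon_i\varepsilon_n$.
Duhamel's formula gives $G_n=1+D^n+O(\varepsilon_n^2)$.
Removing the factors of $W_{n-1}(I)$ one at a time, we get
$$\|W_{n-1}(I)^*D^nW_{n-1}(I)-D^n\|\leq\sum_{i<n}\|[H^i(I),D^n]\|\lesssim\varepsilon_nr^\eta.$$
Thus $C=1+\sum_nD^n+O(r^{2\eta})$, and \eqref{C} follows from Lemma \ref{average}.

Assume that $h$ is regular. Let $I_1,J,I_2$ be the pieces into which $J$ divides $I$, and put
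$$T_n=W_n(I)^*\big(W_n(I_1)\otimes W_n(J)\otimes W_n(I_2)\big).$$
Then $p^\circ_J=\lim_nT_np_JT_n^*$, and $\|T_n-T_{n-1}\|\lesssim\ell_n^\eta$.
Let $k$ be the last index with $\ell_k\geq|J|$.
We have $\|W_k(J)-1\|\lesssim\sum_{j\leq k}|J|^{1+\eta}/\ell_j\lesssim|J|^\eta$, and hence
$$p_J^\circ=W_k(I)^*p_JW_k(I)+O(|J|^\eta).$$
Now let $j\leq k$, and consider $[H^j(I),p_J]$.
The windows containing $J$ contribute $O(|J|^\eta)$, since $h$ is regular and skew-adjoint.
The other windows meeting $J$ form a set of measure at most $2|J|$, and they contribute $O(|J|\ell_j^{\eta-1})=O(|J|^\eta)$.
Therefore $\|p^\circ_J-p_J\|\lesssim(k+1)|J|^\eta$, which proves \eqref{transfer}.
\end{proof}

We now choose $h$ so as to cancel the defect of $p$ to first order.

\begin{lemma}\label{flatten} Let $p$ be an $\eta$-H\"older vacuum, $0<\eta\leq1/2$, and put
$$h(I;y)=[p_I,\;p_{I^-}p_{I^+}].$$
Then \eqref{hyp} holds, and $p$ is $2\eta$-H\"older for the multiplication $\circ$ of Lemma \ref{twist}.
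If $p_t=\rk{u_t}{u_t}$ for a uniformly $\eta$-regular family $u$, then $h$ is regular.
\end{lemma}

\begin{proof}
For rank one projections $P,P'$ at distance $\Delta$, the operator $X=[P,P']$ satisfies
\begin{equation}\label{two}
\|X\|\leq\Delta,\qquad PXP=0,\qquad[X,P]=P-P'+O(\Delta^2).
\end{equation}
This gives the first half of \eqref{hyp}.
Let $I=(x,z)$ and $x<y<y'<z$, and put
$$P=p_I,\qquad P_2=p_{(x,y')}p_{(y',z)},\qquad P_3=p_{(x,y)}p_{(y,y')}p_{(y',z)}.$$
These projections are within $O(r^\eta)$ of each other.
For $X_1=h(I;y')$ and $X_2=h((x,y');y)$, formula \eqref{two} gives, up to errors $O(r^{2\eta})$,
$$[X_1,P]=P-P_2,\qquad[X_2,P]=[X_2,P_2]=P_2-P_3,\qquad PX_1P=PX_2P=0.$$
Hence $(X_1+X_2)P=(P-P_3)P-P(P-P_3)P+O(r^{2\eta})$.
The same formula holds for $h(I;y)+h((y,z);y')$, and the second half of \eqref{hyp} follows.

Let $P'=p_{I^-}p_{I^+}$. The product of $p_{I^-}$ and $p_{I^+}$ for the new multiplication is $CP'C^*$. By \eqref{C} and \eqref{two},
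$$CP'C^*=P'+[h,P]+O(r^{2\eta})=P+O(r^{2\eta}).$$
The last assertion follows from $\|q_Jh\|\leq\|q_Ju_I\|+\|q_J(u_{I^-}u_{I^+})\|$ and the product estimate in Lemma \ref{vacuum},(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{deformation}]
If (ii) holds and $v$ is a normalized unit of $F$, then $V^*p^vV$ is $\eta$-H\"older.
Assume (i). Each application of Lemma \ref{flatten} doubles the H\"older exponent of $p$, and changes the multiplication by a unitary $1+O(r^\eta)$.
After finitely many steps the exponent exceeds $1/2$, and the resulting system $F$ is spatial by Lemma \ref{sewing},(i). Take $V_t=1$.
The last assertion follows from Lemma \ref{vacuum},(i).
\end{proof}

\section{A classification theorem}
By a \textit{triple} we mean $(F,v,c)$, where $F$ is a product system with $d(F)<1/3$, $v$ is a normalized unit of $F$, and $c\in Z(F,v)$.

\begin{definition}\label{model}
A triple $(F,v,c)$ is a \textit{model} of a product system $E$ if there are $\eta\in(1/3,1/2)$, unitaries $V_t:E(t)\to F(t)$ and scalars $\lambda_{s,t}\in\T$ such that $V^*p^vV$ is an $\eta$-regular vacuum of $E$, and the unitaries $C_{s,t}=\lambda_{s,t}V_{s+t}(V_s\otimes V_t)^*$ satisfy
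$$\|C-1\|\lesssim r^\eta,\qquad Cv=v+c+O(r^{2\eta}).$$
\end{definition}

The conditions persist when $\eta$ is decreased within $(1/3,1/2)$.
By Lemma \ref{vacuum},(iv), we may thus assume that $p^v$ is $\eta$-regular and that $c$ is uniformly $\eta$-regular, and we may use one $\eta$ for two given models.

\begin{theorem}\label{main}
\begin{itemize}
\item[(i)] Every product system $E$ with $d(E)<1/3$ has a model.
\item[(ii)] Every triple is a model of some product system $E$, and $d(E)<1/3$.
\item[(iii)] Let $(F,v,c)$ and $(F',v',c')$ be models of $E$ and $E'$. Then $E$ and $E'$ are isomorphic if and only if there is an isomorphism $\theta:F\to F'$ with $\theta v=v'$ and $[\theta c]=[c']$ in $H^2(F',v')$.
\end{itemize}
\end{theorem}

In particular $F$ is determined by $E$ up to isomorphism. We call it the \textit{principal part} of $E$.

For a family $c$ of vectors orthogonal to a unit $v$, we write
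$$h_c=\rk{c}{v}-\rk{v}{c}.$$
Then $h_c(J;y)v_I=c(J;y)$ for $J\subset I$.
So $h_c$ satisfies \eqref{hyp} with $p=p^v$ as soon as $\|c\|\lesssim r^\eta$ and $\|\delta c\|\lesssim r^{2\eta}$.
It is regular if $c$ is uniformly $\eta$-regular.

\begin{proof}[Proof of Theorem \ref{main},(i) and (ii)]
(ii) Apply Lemma \ref{twist} to $F$ and $h_c$, and let $E=(F,\circ)$ and $V_t=1$.
The estimates in Definition \ref{model} are \eqref{C}. By \eqref{transfer}, $p^v$ is an $\eta'$-regular vacuum of $E$ for every $\eta'<\eta$.

(i) Fix $1/3<\eta''<\eta'<\eta<1/2$ such that $E$ has an $\eta$-regular vacuum $p$.
By Lemma \ref{vacuum},(iii), we may assume that $p$ comes from a uniformly $\eta$-regular family.
Let $F=(E,\circ)$ be given by Lemma \ref{flatten}, and let $V_t=1$.
Since $2\eta>1/2$, Lemma \ref{sewing},(i) gives a normalized unit $v$ of $F$ with $\|p^v_t-p_t\|\lesssim t^{2\eta}$.
By \eqref{transfer}, the projections $p^v_J$ formed in $E$ and in $F$ differ by $O(|J|^{\eta'})$.
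Hence $p^v$ is $\eta'$-regular for both systems, and they have the same uniformly $\eta'$-regular families.
The family $v$ is one of them, and so is the family of products $v_sv_t$ formed in $E$, by Lemma \ref{vacuum},(ii).

From now on all tensor decompositions refer to $F$.
Choose $\lambda_{s,t}$ so that $\inpr{Cv}{v}\geq0$.
Then $\|C-1\|\lesssim r^\eta$, and $Cv$ is a multiple of the product $v_sv_t$ in $E$.
Thus $c^0=(1-p^v)Cv$ is uniformly $\eta'$-regular, $\|c^0\|\lesssim r^\eta$, and $Cv=v+c^0+O(r^{2\eta})$.
Associativity in $E$ means that
$$C(I;y')\,C((x,y');y)\quad\text{and}\quad C(I;y)\,C((y,z);y')$$
are proportional. Applying both to $v$ and expanding to first order, we get $\|\delta c^0\|\lesssim r^{2\eta}$.

Form the operators \eqref{Hj} in $F$ from $h_{c^0}$, and put
$$c=\sum_{j\geq0}D^jv=\sum_{j\geq0}\delta(H^jv).$$
This is a cocycle, and $c=c^0+O(r^{2\eta})$ by Lemma \ref{average}.
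The $j$th term is an average of boundedly many values of $c^0$ on intervals of length at most $\ell_j$, so
$\|q_JD^jv\|\lesssim\min(\ell_j^{\eta},|J|^{\eta'})$.
Summing over $j$ shows that $c$ is uniformly $\eta''$-regular. Hence $(F,v,c)$ is a model of $E$.
\end{proof}

Both implications in (iii) depend on the next lemma, which is the source of the bound $1/3$.
On a partition of mesh $\ell$, a regular vector has about $\ell^{2\eta-1}$ cells outside the vacuum.
We shall make an error $\ell^\eta$ on each of them, and so we need $3\eta>1$.

\begin{lemma}\label{iso} Let $1/3<\eta<1/2$, and let $X_t:E(t)\to E'(t)$ be unitaries, defined for small $t$.
Let $p$ be an $\eta$-regular vacuum of $E$ such that $XpX^*$ is an $\eta$-regular vacuum of $E'$.
Assume that $A_{s,t}=X_{s+t}^*(X_s\otimes X_t)$ satisfies
$$\dist(A,\T1)\lesssim r^\eta,\qquad\|[A,p_I]\|\lesssim r^{2\eta}.$$
Then there is an isomorphism $\theta:E\to E'$ such that each $\theta_I$ is a strong limit of scalar multiples of $\bigotimes_{J\in\pi_k(I)}X_J$. Moreover, there are $\lambda_t\in\T$ with
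\begin{equation}\label{close}
\|(\theta_t-\lambda_tX_t)\xi\|\lesssim t^{3\eta/2}(\|\xi\|+[\xi]),\qquad\xi\in E(t).
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi$ be a partition of $I$ into $n$ cells of length at most $\ell$, let $\pi'$ be a simple refinement, and put $X_\pi=\bigotimes_{J\in\pi}X_J$.
Then $X_{\pi'}=X_\pi\prod_JA_J$, where $A_J$ is a value of $A$ if $J$ is cut, and $A_J=1$ otherwise.
Let $u_J$ be a normalized vector in the range of $p_J$, and let $\mu_J\in\T$ be the phase of $\inpr{A_Ju_J}{u_J}$. By assumption we can write
$$A_J=\mu_JR(b_J)A^0_J,\qquad A^0_Ju_J=u_J,\qquad\|A^0_J-1\|\lesssim\ell^\eta,\qquad\|b_J\|\lesssim\ell^{2\eta}.$$

Let $\cN=\sum_{J\in\pi}q_J$. Then $\inpr{\cN\xi}{\xi}\leq n\ell^{2\eta}[\xi]^2$.
The unitary $\prod_JA^0_J$ commutes with the projections $q_J$.
On the subspace $\cN=m$ its distance from $1$ is at most $2$ and is $O(m\ell^\eta)$. Hence
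$$\Big\|\Big(\prod_JA^0_J-1\Big)\xi\Big\|^2\lesssim\ell^\eta\inpr{\cN\xi}{\xi}\leq n\ell^{3\eta}[\xi]^2.$$
Next, $\prod_JR(b_J)=\exp(a^*-a)$ with $a=\sum_J\rk{u_J}{b_J}$.
Put $\sigma=\sum_J\|b_J\|^2\lesssim n\ell^{4\eta}$.
The Cauchy--Schwarz inequality gives $\|a\xi\|^2\leq\sigma\inpr{\cN\xi}{\xi}$, and $[a,a^*]\leq\sigma$. Hence
$$\Big\|\Big(\prod_JR(b_J)-1\Big)\xi\Big\|^2\leq\|(a^*-a)\xi\|^2\lesssim n\ell^{4\eta}\big(\|\xi\|^2+n\ell^{2\eta}[\xi]^2\big).$$
Suppose that $n\lesssim|I|/\ell$, with $|I|$ in a fixed bounded range. Then, with $\mu=\prod_J\mu_J$,
\begin{equation}\label{step}
\|(X_{\pi'}-\mu X_\pi)\xi\|\lesssim|I|^{1/2}\ell^{(3\eta-1)/2}(\|\xi\|+[\xi]).
\end{equation}

We apply this to the partitions $\pi_k(I)$, starting from a fixed large $k$, and divide at each step by the scalar $\mu$.
As $3\eta>1$, the resulting multiples of $X_{\pi_k(I)}$ converge on regular vectors.
By Lemma \ref{vacuum},(ii), they converge strongly to an isometry $\theta_I$, for every interval $I$, and this family is Borel.
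For short $I$, summing \eqref{step} over dyadic $\ell\leq2|I|$ gives \eqref{close} with $\lambda_t=1$.
The assumptions are symmetric in $X$ and $X^*$, so suitable multiples of $X_{\pi_k(I)}^*$ converge strongly as well. Therefore $\theta_I$ is unitary.
By \eqref{grid} and \eqref{step}, $\theta_{s+t}$ is a scalar multiple of $\theta_s\otimes\theta_t$.
The scalars satisfy the identity in (A1), and can be removed by changing the phases of $\theta_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main},(iii)]
Let $V,C$ and $V',C'$ belong to the two models, with a common $\eta$.

Assume first that $\theta$ exists. We may then identify $(F,v)$ with $(F',v')$, so that $c'-c=\delta b$.
Since $b_t\perp v_t$, we have
$$\sqrt2\,\|b_t\|=\|b_tv_t+v_tb_t\|\leq\|b_{2t}\|+O(t^\eta).$$
As $b$ is bounded and $\eta<1/2$, it follows that $\|b_t\|\lesssim t^\eta$.
Put $X_t=V_t'^*R(b_t)V_t$ and $p=V^*p^vV$.
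The vacuum $XpX^*$ is within $O(t^\eta)$ of $V'^*p^vV'$, so it is $\eta$-regular.
Up to a scalar, $V_{s+t}A_{s,t}V_{s+t}^*$ equals
$$R(b_{s+t})^*\,C'\,\big(R(b_s)\otimes R(b_t)\big)\,C^*.$$
Each of the four factors is $1+O(r^\eta)$. Expanding to first order, we see that their product maps $v$ to
$$v+c'-c-\delta b+O(r^{2\eta})=v+O(r^{2\eta}).$$
Thus Lemma \ref{iso} applies, and $E$ is isomorphic to $E'$.

Conversely, let $\Theta:E\to E'$ be an isomorphism, and let $X_t:F(t)\to F'(t)$ be a multiple of $V'_t\Theta_tV_t^*$ by a phase, chosen so that $\inpr{X_tv_t}{v'_t}\geq0$. Then
\begin{equation}\label{rel}
X_{s+t}C_{s,t}=\omega_{s,t}\,C'_{s,t}(X_s\otimes X_t),\qquad\omega_{s,t}\in\T.
\end{equation}
Both $\Theta V^*p^vV\Theta^*$ and $V'^*p^{v'}V'$ are $\eta$-regular vacua of $E'$.
By Lemma \ref{vacuum},(iv), we can write $X_t=R(b_t)Y_t$ with $b_t\perp v'_t$, $\|b_t\|\lesssim t^\eta$ and $Y_tv_t=v'_t$.
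By \eqref{rel}, the unitary $Y_{s+t}^*(Y_s\otimes Y_t)$ is within $O(r^\eta)$ of a scalar, and it fixes $v$.
Lemma \ref{iso}, applied to $Y$, gives an isomorphism $\theta:F\to F'$ that maps $\C v_t$ to $\C v'_t$.
Multiplying by a character, we may assume that $\theta v=v'$.
Then \eqref{close} with $\xi=v$ shows that $\lambda_t=1+O(t^{3\eta/2})$, and with $\xi=c$ it shows that
$$\theta c=Yc+O(r^{3\eta/2}).$$
Now apply \eqref{rel} to $v$. To first order, this gives
$$v'+b_{s+t}+Yc=\omega\,(v'+c'+b_sv'_t+v'_sb_t)+O(r^{2\eta}).$$
Comparing the components along $v'$, we get $\omega=1+O(r^{2\eta})$. Therefore
$$\theta c-c'+\delta b=O(r^{3\eta/2}).$$
The left-hand side is a cocycle, and $3\eta/2>1/2$. By Lemma \ref{sewing},(ii) it is a coboundary, so $[\theta c]=[c']$.
\end{proof}

\begin{corollary}\label{cor} Let $(F,v,c)$ be a model of $E$.
\begin{itemize}
\item [(i)] If $[c]=0$, then $E$ is isomorphic to $F$. If $[c]\neq0$, then $E$ is of type III.
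\item [(ii)] The automorphism group of $F$ acts transitively on its normalized units.
\item [(iii)] If $(F',v',c')$ is a model of $E'$, then $(F\otimes F',v\otimes v',c\otimes v'+v\otimes c')$ is a model of $E\otimes E'$.
\end{itemize}
\end{corollary}

\begin{proof}
If $G$ is a product system with $d(G)<1/3$ and $w$ is any normalized unit of $G$, then $(G,w,0)$ is a model of $G$, by Lemma \ref{vacuum},(iv).
So (i) and (ii) follow from Theorem \ref{main},(iii).
For (iii), take the tensor product of the data in Definition \ref{model}, and use $1-p_J\otimes p'_J\leq q_J\otimes1+1\otimes q'_J$.
\end{proof}

\section{Examples}
\subsection{Principal parts of type I}
For $1\leq N\leq\infty$, with $\C^\infty=\ell^2$, let
$$\Gamma_N(t)=\bigoplus_{n\geq0}L^2\big(\{0<x_1<\dots<x_n<t\},(\C^N)^{\otimes n}\big).$$
The multiplication is concatenation of configurations $\sigma=(x_1,\dots,x_n)$, and $v_t$ is the vector $1$ in the summand $n=0$.
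By \cite[Chapters 3 and 6]{Arv}, the $\Gamma_N$ are mutually non-isomorphic and exhaust the non-trivial type I systems.
The automorphisms of $\Gamma_N$ fixing $v$ are those given by $U^{\otimes n}$ with $U\in U(N)$.
The projection $q_J$ selects the configurations that meet $J$. Bounded functions with finitely many components are therefore $\eta$-regular for all $\eta<1/2$, and $d(\Gamma_N)=0$.

A \textit{kernel} is a translation invariant measurable function $K(\sigma)\in(\C^N)^{\otimes n}$ of configurations in $\R$ with $n\geq2$ points, which vanishes if $x_n-x_1>1$.
We regard it as a function of the gaps $g_i=x_{i+1}-x_i$, and we write $K\in L^2$ if $\sum_n\int\|K\|^2dg<\infty$.
We call $K$ \textit{regular} if, for some $\eta>1/3$,
\begin{equation}\label{regK}
\sum_n\int_{x_1<0<x_n,\ \sigma\cap J\neq\emptyset}\|K(\sigma)\|^2d\sigma\lesssim|J|^{2\eta}
\end{equation}
for all intervals $J$, short or not.
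Let $1_I$ be the indicator of the configurations contained in $I$. For a regular kernel,
$$c^K(I;y)=(1_I-1_{I^-}-1_{I^+})K$$
defines an element of $Z(\Gamma_N,v)$. Let $E_{N,K}$ be the product system with model $(\Gamma_N,v,c^K)$.

\begin{theorem}\label{fock}
\begin{itemize}
\item[(i)] Every product system of dimension less than $1/3$ whose principal part is of type I$_N$ is isomorphic to $E_{N,K}$ for some regular kernel $K$.
\item[(ii)] $E_{N,K}$ and $E_{N',K'}$ are isomorphic if and only if $N=N'$ and there is $U\in U(N)$ such that the kernel $(U^{\otimes n}K-K')_{n\geq2}$ belongs to $L^2$.
\item[(iii)] $E_{N,K}$ is of type I$_N$ if $K\in L^2$, and of type III otherwise.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorem \ref{main} and Corollary \ref{cor}, it suffices to show that $K\mapsto[c^K]$ is onto $H^2(\Gamma_N,v)$, and that $[c^K]=0$ exactly when $K\in L^2$.

If $K\in L^2$, then $c^K=\delta b$ with $b(I)=1_IK$.
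Conversely, let $c^K=\delta b$, and fix a short interval $I$.
Summing this identity along a partition of $I$, we get $K=b(I)$ almost everywhere on the configurations in $I$ that are not contained in a single cell.
Letting the mesh tend to $0$ shows that $1_IK$ is square integrable. So the part of $K$ with small diameter $x_n-x_1$ is in $L^2$.
The rest is in $L^2$ because \eqref{regK} with $J=(-1,1)$ says that $\sum_n\int(x_n-x_1)\|K\|^2dg<\infty$.

Let $c$ be a uniformly $\eta$-regular cocycle with $\eta>1/3$.
Form \eqref{Hj} from $h_c$ with $\ell_0\leq1$, and put $B^j=H^jv$.
By Lemmas \ref{average} and \ref{sewing},(ii), $c$ is cohomologous to $\sum_j\delta B^j$.
Define translation invariant functions on configurations by
$$K^j=\frac1{\ell_j}\int_\R c(w_j(m);m)\,dm.$$
Each $K^j$ is locally square integrable, and is supported on configurations of diameter at most $\ell_j$.
Only the windows containing an endpoint of $I$ contribute to $B^j(I)-1_IK^j$, so this vector has norm $O(\ell_j^\eta)$.
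Hence $b(I)=\sum_j(B^j(I)-1_IK^j)$ is a bounded family, and
$$\sum_j\delta B^j=\delta b+c^K.$$
Here $K=\sum_jK^j$ on configurations with at least two points, where the sum is finite; the one-point part of $K^j$ is annihilated by $\delta$.
On the domain of integration in \eqref{regK}, only windows containing $0$ contribute to $K^j$, so $K^j$ has $L^2$-norm $O(\min(\ell_j,|J|)^\eta)$ there.
Summing over $j$ shows that $K$ is regular.
\end{proof}

\begin{example}\label{power}
Suppose that $K$ has finitely many non-zero components and that, for some $0<\mu<1/3$,
\begin{equation}\label{tail}
\sum_n\int_{x_n-x_1>\rho}\|K\|^2dg\lesssim\rho^{-\mu}.
\end{equation}
For given gaps, the positions allowed in \eqref{regK} have measure at most $\min(x_n-x_1,n|J|)$. So $K$ is regular with $2\eta=1-\mu$.
For instance, take $N=1$ and a single component
$$K=\kappa\,(x_n-x_1)^{-(n-1+\mu)/2}.$$
The resulting systems, indexed by $n\geq2$, $\kappa>0$ and $0<\mu<1/3$, are of type III and mutually non-isomorphic.
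\end{example}

\subsection{Toeplitz CAR flows}
Following \cite{IS2}, let $\fA(\cK)$ be the CAR algebra generated by operators $a(f)$, linear in $f\in\cK$.
Let $\omega_A$ be the quasi-free state with $\omega_A(a(f)a(g)^*)=\inpr{Af}{g}$.
Let $P_I$ be the projection of $L^2(\R,\C^2)$ onto $\cK_I=L^2(I,\C^2)$.
For $0<\nu\leq1/4$ and $\kappa>0$ we consider the symbol
$$\Phi(k)=\frac12\begin{pmatrix}1&e^{i\varphi(k)}\\e^{-i\varphi(k)}&1\end{pmatrix},\qquad\varphi(k)=\kappa(1+k^2)^{-\nu}.$$
Let $M_\Phi$ be the associated Fourier multiplier, and let $A$ be its compression to $\cK_{(0,\infty)}$.
The shift $S_t$ induces an $E_0$-semigroup $\alpha$ in the GNS representation $\pi_A$ of $\omega_A$, the Toeplitz CAR flow. We denote its product system by $E_\Phi$.
Powers' example is the case $\kappa=1$, $\nu=1/5$.

Let $\cG$ be the inverse Fourier transform of $\varphi$, a multiple of a Bessel kernel.
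It is real, even and smooth away from $0$, and it decays exponentially.
Near $0$ it is asymptotic to a positive multiple of $|x|^{2\nu-1}$, and $|\cG^{(m)}(x)|\lesssim|x|^{2\nu-1-m}$ (see \cite[Chapter V]{St}).

\begin{theorem}\label{toeplitz} We have $d(E_\Phi)\leq1-4\nu$.
If $\nu>1/6$, then $E_\Phi$ is isomorphic to $E_{2,K}$, where $K$ has the single component
$$K(x_1,x_2)=\tfrac12\,\cG(x_2-x_1)\,(e_1\otimes e_2-e_2\otimes e_1),\qquad x_2-x_1\leq1.$$
\end{theorem}

\begin{proof}
Let $\mathsf R$ be a self-adjoint unitary implementing the grading of the type I factor generated by $\pi_A$.
By \cite[Section 2]{IS2}, left multiplication by $i\pi_A(a(f))\mathsf R$ defines an irreducible representation $\pi_t$ of $\fA(\cK_{(0,t)})$ on $E_\Phi(t)$, which is quasi-equivalent to the restriction of $\pi_A$.
Left multiplication by $\mathsf R\alpha_t(\mathsf R)$ defines self-adjoint unitaries $\gamma_t$ that implement the grading, and $\gamma_{s+t}=\gamma_s\otimes\gamma_t$.
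Directly from these definitions,
\begin{equation}\label{JW}
\pi_{s+t}(a(f))=\pi_s(a(f))\otimes1,\qquad\pi_{s+t}(a(S_sg))=\gamma_s\otimes\pi_t(a(g))
\end{equation}
for $f\in\cK_{(0,s)}$ and $g\in\cK_{(0,t)}$.
The same applies to the constant symbol $Q$, the projection onto $e_+$, where $e_\pm=(1,\pm1)/\sqrt2$.
The system $E_Q$ is the antisymmetric Fock system. We identify it with $\Gamma_2$ by writing creation operators in increasing order of their positions, with the label $e_1$ for a particle in the state $e_-$ and the label $e_2$ for a hole in the state $e_+$.

Let $T$ be convolution by $\cG$ in the first coordinate of $\C^2$ and zero in the second, so that $M_\Phi=e^{iT}Qe^{-iT}$.
Put $T_I=P_ITP_I$ and $B=T_I-T_{I^-}-T_{I^+}$. For any $\eta<2\nu$ we have
\begin{equation}\label{est}
\|T_I\|\lesssim r^{2\nu},\qquad\|(1-P_I)TP_I\|_\HS\lesssim r^\eta,\qquad\|B\|_1\lesssim r^{2\nu},
\end{equation}
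where $\|\cdot\|_1$ is the trace norm.
The first two estimates follow by integrating $|\cG(x)|$ over $(-r,r)$ and $\min(|x|,r)\cG(x)^2$ over $\R$.
For the third, divide $(-r,0)\times(0,r)$ into squares, three of each side length $\ell=2^{-j}r$, $j\geq1$, at distance at least $\ell$ from the origin.
After rescaling to the unit square, $\cG(x-x')$ is $\ell^{2\nu-1}$ times a uniformly smooth kernel on each of them.
Each square therefore contributes $O(\ell^{2\nu})$ to the trace norm.

Let $Q_J=e^{iT_J}Qe^{-iT_J}$, a projection on $\cK_J$.
In the state $\omega_A$, the expected number of particles and holes relative to $Q_J$ is
\begin{align*}
&\|(1-M_\Phi)e^{iT_J}QP_J\|_\HS^2+\|M_\Phi e^{iT_J}(1-Q)P_J\|_\HS^2\\
&\qquad\leq2\|(e^{iT_J}-e^{iT})P_J\|_\HS^2\leq2\|(1-P_J)TP_J\|_\HS^2\lesssim|J|^{2\eta}.
\end{align*}
We used $(1-M_\Phi)e^{iT}Q=M_\Phi e^{iT}(1-Q)=0$, Duhamel's formula and \eqref{est}.
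The finiteness of this number implies that $\pi_{|J|}$ is equivalent to the Fock representation of $\omega_{Q_J}$ (see \cite[Section 2.3]{IS2}).
Let $p_J$ be the projection onto its Fock vacuum.
Since $q_J$ is dominated by the number operator, we get $\omega_A(q_J)\lesssim|J|^{2\eta}$.
So the eigenvectors of the density operator of $\omega_A$ on $E_\Phi(1)$ with non-zero eigenvalue are $\eta$-regular.
For bounded $f$, the operators $\pi_1(a(f))$ and their adjoints preserve regularity, because $p_J$ commutes with $\pi_1(a(f-P_Jf))$ and $\|P_Jf\|\lesssim|J|^{1/2}$.
By irreducibility $p$ is an $\eta$-regular vacuum. This proves $d(E_\Phi)\leq1-4\nu$.

Choose a Borel section $u_t$ of normalized vectors in the range of $p_t$.
Let $V_I:E_\Phi(I)\to E_Q(I)$ be the unitary that maps $u_I$ to $v_I$ and intertwines $a(f)$ with $a(e^{-iT_I}f)$.
We have $\gamma_tu_t=\pm u_t$, and both $p_{(0,t)}$ and $\gamma_{(0,t)}$ tend strongly to $1$ on $E_\Phi(1)$.
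Hence the sign is $+$ for small $t$, and $V_t$ preserves the grading.
By \eqref{JW}, the unitary $V_I(V_{I^-}\otimes V_{I^+})^*$ implements the Bogoliubov transformation $W(1)$, where
$$W(\tau)=e^{-i\tau T_I}e^{i\tau(T_I-B)},\qquad W'(\tau)=-iB(\tau)W(\tau),\qquad B(\tau)=e^{-i\tau T_I}Be^{i\tau T_I}.$$
The second quantization of a trace class operator satisfies $\|d\Gamma(X)\|\leq\|X\|_1$, and $\|B(\tau)-B\|_1\lesssim r^{4\nu}$ by \eqref{est}.
Solving the second quantized equation, we see that a suitable multiple $C$ of this unitary satisfies
$$C=1-i\,d\Gamma(B)+O(r^{4\nu}).$$
Since $\tr(QB)=0$, only the block $(1-Q)BQ$ contributes to $d\Gamma(B)v$.
It creates a particle at $x$ and a hole at $x'$, on opposite sides of $y$, with amplitude $\cG(x-x')/2$.
Ordering the two points, we get $d\Gamma(B)v=c^K$.

If $\nu>1/6$, choose $1/3<\eta<2\nu$. Then $K$ satisfies \eqref{tail} with $\mu=1-2\eta$, and $(\Gamma_2,v,c^{-iK})$ is a model of $E_\Phi$.
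The factor $-i$ is removed by a scalar $U\in U(2)$.
\end{proof}

\begin{remark}
Since $U\otimes U$ acts on $e_1\otimes e_2-e_2\otimes e_1$ by $\det U$, the flows with $1/6<\nu\leq1/4$ and $\kappa>0$ are mutually non cocycle conjugate.
The parameter $\nu$ was separated in \cite{IS2}, whereas the Besov conditions used there do not depend on $\kappa$.
Theorem \ref{deformation} applies to all $0<\nu\leq1/4$.
\end{remark}

\begin{remark}
Let $F$ be the $L^2$-system of a factorizing measure class of random closed sets \cite{T1}, \cite{L}, with the unit given by the empty set.
Then $q_J$ is the indicator of the event that the random set meets $J$.
If this event has probability $O(|J|^{1-\mu})$ for one probability measure in the class, then bounded functions are regular, and $d(F)\leq\mu$.
This is the case for the zero set of a Bessel process, of Hausdorff dimension $\mu$, whose first point is given an exponential distribution.
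So there are type II systems of dimension less than $1/3$.
By Corollary \ref{cor},(iii), their tensor products with Powers' example are type III systems whose principal part is of type II, and hence are not isomorphic to any $E_{N,K}$.
\end{remark}

\end{document}
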